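\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\setlist[enumerate]{label=(\alph*),itemsep=0mm}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\X}{\mathbb X}
\newcommand{\fA}{\mathfrak A}
\newcommand{\fB}{\mathfrak B}
\newcommand{\fL}{\mathfrak L}
\newcommand{\fP}{\mathfrak P}
\newcommand{\fS}{\mathfrak S}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fk}{\mathfrak k}
\newcommand{\mC}{\mathcal C}
\newcommand{\mW}{\mathcal W}
\newcommand{\mY}{\mathcal Y}
\newcommand{\e}{{\rm e}}
\newcommand{\ii}{{\rm i}}
\newcommand{\rd}{{\rm d}}
\newcommand{\gr}{{\rm gr}}
\newcommand{\hT}{\widehat T}
\newtheorem{thm}{Theorem}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{definition}[thm]{Definition}
\newtheorem{assumption}[thm]{Assumption}
\newtheorem{example}[thm]{Example}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

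\begin{document}
\title{Fluctuation theorem and linear response in interacting fermionic mover systems at arbitrary coupling}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We couple a finite quantum sample to free fermionic leads at different positive temperatures and chemical potentials through an arbitrary even polynomial interaction. For leads with linear dispersion and analytic, nowhere vanishing contact functions, we prove that the transported energies and particle numbers satisfy a full large deviation principle. Neither the coupling, nor the interaction in the sample, nor the bias has to be small. For an irreducible sample, the limiting cumulant generating function is real analytic in the counting fields, the thermodynamic parameters, and the coupling constants. This yields the central limit theorem and, under time reversal invariance, the Gallavotti--Cohen symmetry, the Green--Kubo formula, and the Onsager relations. In particular, these laws hold for the Anderson and Kondo models with such contacts at all couplings and all positive temperatures.
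\end{abstract}

\section{Introduction}

A small quantum system between large reservoirs at different temperatures is the simplest arrangement in which nonequilibrium thermodynamics can be tested against Hamiltonian dynamics. In the algebraic framework of Ruelle \cite{R}, the reservoirs are infinite from the start and a nonequilibrium steady state (NESS) arises as a large time limit of a decoupled initial state. The heat flux in such a state is expected to obey three general laws. Its derivative at equilibrium should be given by the Green--Kubo formula and satisfy the Onsager relations. Its typical fluctuations should be Gaussian. Its rare fluctuations should satisfy a large deviation principle with the symmetry of Gallavotti and Cohen \cite{GC}. We refer to \cite{JOPP,DJP} for accounts of this program.

For quasifree fermions, such questions reduce to 1-particle scattering theory. In this way, the NESS of the XY chain was constructed in \cite{AP}, and Aschbacher \cite{A} computed the heat flux of general translation invariant quasifree chains by sorting the particles into right movers and left movers. The Green--Kubo formula is proved in \cite{AJPP}, and the fluctuations are described by the determinant formula of Levitov and Lesovik \cite{LL,JOPP}.

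In the presence of interactions, the proofs of the three laws known to us all need a small parameter. The NESS was constructed for weak coupling in \cite{JP} and for weak interaction in \cite{FMU,CMP}. In these regimes, the Green--Kubo formula was established in \cite{JOP1,JOP2} and the central limit theorem in \cite{JPP}. Large deviations were obtained at weak coupling by De Roeck \cite{dR} for bosonic reservoirs and by Benoist et al.\ \cite{BBJPP} for the spin-fermion model. The fluctuation symmetry at finite time is an algebraic identity \cite{Ku}, and its formal consequences are well understood \cite{G,LS,AGMT,EHM}. The difficulty lies in the existence and the regularity of the large time limit. The standard models of interacting transport, in which the Coulomb repulsion is much larger than the tunneling rate, are outside the reach of the results just mentioned.

In this paper, we prove the three laws without a small parameter. The sample is any finite quantum system. Each channel of the leads touches it through one contact function, and the interaction is any even selfadjoint polynomial in the sample observables and the contact fields. We show that the energies and particle numbers exchanged with the reservoirs satisfy a large deviation principle on the whole space. If the sample is irreducible, which is a condition of finite-dimensional linear algebra, the limiting cumulant generating function is real analytic in all its arguments (Theorem \ref{thm:main}). Hence, there is no phase transition in the steady fluxes or in their statistics. The fluctuation symmetry, the Green--Kubo formula, and the Onsager relations follow (Theorem \ref{thm:sym}).

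The proof studies the evolution of the normally ordered moments of the state, with a weight that discounts movers which have left the sample. This construction is a version of the complex translation of \cite{JP}, and it is close to the hierarchical equations of motion of \cite{TK,JZY}. Two arguments then take the place of perturbation theory. First, a mover far from the sample is a spectator whose weight decays. This bounds the essential spectral radius by a fixed fraction of the spectral radius, whatever the value of the latter. The model for this step is the pull-through technique used for massive quantum fields, see \cite{DG}. Second, the outgoing movers keep a record of what the interaction has done to the sample. This allows us to deduce a Perron--Frobenius property, in the spirit of \cite{EH}, from the algebraic irreducibility of the sample.

The price is a hypothesis on the leads. We take the dispersion to be linear and the contact functions to be analytic in a strip, an assumption of the type made in \cite{JP,JOP1,BBJPP}. Lattice leads with band edges, such as the chains of \cite{A}, are not covered, and neither is zero temperature.

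\vspace{2mm}
The sections have the following contents.

{\it Section \ref{sec:sys} (Interacting open systems)}\, The model and the assumptions are stated.

{\it Section \ref{sec:fcs} (Counting statistics)}\, We define the law of the transported quantities and express its generating function through a tilted interaction.

{\it Section \ref{sec:tr} (Transfer semigroup)}\, The tilted dynamics is realized as a positive semigroup on a Hilbert space of moments and is shown to be quasi-compact.

{\it Section \ref{sec:irr} (Irreducibility)}\, We prove that this semigroup has a simple dominant eigenvalue.

{\it Section \ref{sec:hf} (Heat flux fluctuations)}\, This section contains the main theorems and the examples.

{\it Appendix \ref{app} (Peripheral spectrum)}\, We record the elementary facts on positive semigroups used in Section \ref{sec:irr}.

\section{Interacting open systems}
\label{sec:sys}

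We begin with the observables and the dynamics. Throughout, $\hbar=k_B=1$, graded means $\mathbb Z_2$-graded, and $[\cdot,\cdot]_\gr$ is the graded commutator. Scalar products are antilinear in the first argument.

\begin{definition}[System]
Let $m$ be the number of channels and $M$ the number of reservoirs, and let channel $j$ belong to reservoir $k(j)$.
\begin{enumerate}
\item The 1-particle Hilbert space of the leads is $\fh:=L^2(\R,\rd E)\otimes\C^m$. The sample is a finite-dimensional graded $C^*$-algebra $\fS$. The algebra of observables $\fA$ is the graded tensor product of $\fS$ and ${\rm CAR}(\fh)$.
\item The free dynamics $\tau_0$ acts trivially on $\fS$, and $\tau_0^t(a^*(f)):=a^*(\e^{\ii tE}f)$.
\item Each channel $j$ carries a normalized contact function $f_j\in L^2(\R)$, regarded as a vector of $\fh$ in that channel. With $\bar j:=j+m$ and $\overline{j+m}:=j$, we set $\psi_j:=a^*(f_j)$ and $\psi_{\bar j}:=a(f_j)$. The algebra generated by $\fS$ and $\psi_1,\dots,\psi_{2m}$ is denoted by $\fL$.
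\item An interaction is an even selfadjoint element $V\in\fL$. The dynamics $\tau$ is the perturbation of $\tau_0$ by $V$.
\end{enumerate}
\end{definition}

After a Fourier transform, a channel is a line with coordinate $x$ on which all particles travel to the right at unit velocity. It is an unfolded lead: the region $x<0$ contains the movers approaching the sample and the region $x>0$ those leaving it.

For $I\subseteq\{1,\dots,2m\}$, let $\psi_I$ be the product of the $\psi_r$ with $r\in I$ in increasing order. Every interaction has a unique expansion
\begin{equation}
V=\sum_I\psi_IV_I,\qquad V_I\in\fS .
\end{equation}
The coefficient $V_I$ has the parity of $|I|$, and the set of coefficients is closed under adjoints up to signs. The coefficient $H_S:=V_\emptyset$ is the Hamiltonian of the sample.

\begin{assumption}[Contacts and sample]\label{ass}\hfill
\begin{enumerate}
\item There is $\gamma_0>0$ such that each $f_j$ is holomorphic in the strip $|{\rm Im}\,E|<\gamma_0$ and, for all $c>0$,
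\[
\sup_{|y|<\gamma_0}\int\rd E\;\e^{c|E|}\,|f_j(E+\ii y)|^2<\infty .
\]
\item The functions $f_j$ have no real zeros.
\item The $V_I$ generate $\fS$ as a unital algebra, and every even central element of $\fS$ is a scalar.
\end{enumerate}
\end{assumption}

Gaussian contact functions of any width satisfy (a) and (b). If (c) holds, we call the sample irreducible.

\begin{remark}\label{rem:red}
Every system splits into irreducible ones. Replace $\fS$ by the graded subalgebra generated by the $V_I$. Each minimal even central projection $P$ of this subalgebra commutes with $V$ and with all the fields, and the interaction $PV$ satisfies (c) for the sample $P\fS$.
\end{remark}

For $X\in\fL$, we set $\partial_rX:=[\psi_{\bar r},X]_\gr$. This is an odd derivation which vanishes on $\fS$ and satisfies $\partial_r\psi_{r'}=\delta_{r,r'}$. The elements $\partial_{r_1}\cdots\partial_{r_n}V$ with $n\ge1$ are called the derivatives of $V$.

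\begin{lemma}[Generators]\label{lem:gen}\hfill
\begin{enumerate}
\item Each $V_I$ with $I\ne\emptyset$ is a polynomial in the $\psi_r$ and the derivatives of $V$.
\item If the sample is irreducible, the elements $\e^{\ii tH_S}V_I\e^{-\ii tH_S}$ with $t\in\R$ and $I\neq\emptyset$ generate $\fS$ as a unital algebra.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Applying all $\partial_r$ with $r\in I$ to $V$ gives $\pm V_I+\sum_{I'\supsetneq I}\pm\psi_{I'\setminus I}V_{I'}$. The claim follows by downward induction on $|I|$.

(b) These elements generate a graded unital $*$-subalgebra $\fS_0$ which is invariant under $[H_S,\cdot\,]$. Derivations of finite-dimensional $C^*$-algebras are inner. Hence, there is an even $H_0\in\fS_0$ such that $H_S-H_0$ commutes with $\fS_0$. It then commutes with $H_0$, and therefore with $H_S$. Being even and central in $\fS$, it is a scalar. Thus, $H_S\in\fS_0$ and $\fS_0=\fS$.
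\end{proof}

\section{Counting statistics}
\label{sec:fcs}

We now introduce the probability measure whose large time behavior is the subject of the paper. From here on, Assumption \ref{ass} (a) is in force.

\begin{definition}[Initial state]
The thermodynamic parameters are
\[
Y:=(\beta_1,-\beta_1\mu_1,\dots,\beta_M,-\beta_M\mu_M)\in\mY:=((0,\infty)\times\R)^M .
\]
Let $\omega_Y$ be the gauge-invariant quasifree state on ${\rm CAR}(\fh)$ whose density in channel $j$ is $\varrho_j(E):=(1+\e^{\beta_k(E-\mu_k)})^{-1}$ with $k=k(j)$. The initial state is $\omega:=\omega_S\otimes\omega_Y$, where $\omega_S$ is any even state of $\fS$.
\end{definition}

We use the Araki--Wyss representation \cite{AW}. Let $\fk:=L^2(\R,\rd E)\otimes\C^{2m}$, and let $b$, $b^*$, and $\Omega$ be the fields and the vacuum of the fermionic Fock space over $\fk$. The symbol $b^\#$ stands for $b$ or $b^*$. Channel $j$ of $\fk$ describes particles added to channel $j$ of $\fh$, and channel $\bar j$ describes particles removed from it. The contact fields are represented by
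\begin{equation}\label{aw}
\psi_r=b^*(u_r)+b(u_{\bar r}),
\end{equation}
where $u_r$ lies in channel $r$ and
\[
u_j(E):=\sqrt{1-\varrho_j(E)}\,f_j(E),\qquad u_{\bar j}(E):=\sqrt{\varrho_j(-E)}\;\overline{f_j(-E)} .
\]
A general field $a^*(f)$ is represented by the same formulas with $f$ in place of $f_j$. Taking the graded tensor product with the GNS space of $\omega_S$, we represent $\omega$ by a vector $\Psi=\Psi_S\otimes\Omega$. The dynamics $\tau_0$ and $\tau$ are implemented by $L_0:=\rd\Gamma(E)$ and $L:=L_0+V$.

For $\alpha\in\R^{2M}$, let $\hat\alpha$ be the operator on $\fk$ which multiplies channel $j$ by $\alpha_{2k-1}E+\alpha_{2k}$ and channel $\bar j$ by $\alpha_{2k-1}E-\alpha_{2k}$, where $k=k(j)$. The formula $\alpha\cdot K:=\rd\Gamma(\hat\alpha)$ defines commuting selfadjoint operators $K_1,\dots,K_{2M}$ which annihilate $\Psi$. They measure the excess energy and the excess particle number of each reservoir.

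\begin{definition}[Counting statistics]
The counting statistics $\mathbb P_t$ is the joint spectral measure of $K$ in the vector $\e^{-\ii tL}\Psi$. Its generating function is
\[
\chi_t(\alpha):=\int_{\R^{2M}}\rd\mathbb P_t(z)\;\e^{-\alpha\cdot z}.
\]
The flux observables are $\Phi_p:=\ii[V,K_p]\in\fA$ for $1\le p\le 2M$.
\end{definition}

This is the standard infinite volume form of the two-time measurement protocol, see \cite{JOPP}. One measures the energies and particle numbers of the reservoirs at the times $0$ and $t$, and $z$ is the difference of the outcomes. The entropy produced in the reservoirs is $Y\cdot z$.

We regard the elements of $\fk$ also as functions of the position $x$, so that $\e^{-\ii tE}f$ is the translate $f_t:=f(\cdot-t)$. We fix $\gamma$ with $0<\gamma<\min\{\gamma_0,\pi/\beta_1,\dots,\pi/\beta_M\}$ and set
\[
\fk_\gamma:=\{f\in\fk\,|\,\e^{\gamma|x|}f\in\fk\}.
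\]
Let $\fP$ be the $*$-algebra of polynomials in the elements of $\fS$ and the fields $b^\#(f)$ with $f\in\fk_\gamma$.

\begin{lemma}[Tilted interaction]\label{lem:tilt}
For $\alpha\in\R^{2M}$, set $u_r^\alpha:=\e^{-\hat\alpha/2}u_r$.
\begin{enumerate}
\item The vector $u_r^\alpha$ is a Schwartz function of $E$ and belongs to $\fk_\gamma$. As an element of $\fk_\gamma$, it is locally real analytic in $(Y,\alpha)$. Under Assumption \ref{ass} (b), it has no real zeros as a function of $E$.
\item There is an algebra homomorphism $\pi_\alpha:\fL\to\fP$ which is the identity on $\fS$ and satisfies $\pi_\alpha(\psi_r)=b^*(u_r^\alpha)+b(u_{\bar r}^{-\alpha})$. For $X\in\fL$,
\begin{align}
[b(f),\pi_\alpha(X)]_\gr&=\sum_r(f,u_r^\alpha)\,\pi_\alpha(\partial_rX),\label{com1}\\
[b^*(f),\pi_\alpha(X)]_\gr&=\sum_r(u_{\bar r}^{-\alpha},f)\,\pi_\alpha(\partial_rX).\label{com2}
\end{align}
\item With $V_\alpha:=\pi_\alpha(V)$, we have $\chi_t(\alpha)=\|\e^{-\ii t(L_0+V_\alpha)}\Psi\|^2$.
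\end{enumerate}
\end{lemma}

\begin{proof}
(a) The function $(1+\e^\zeta)^{-1/2}$ extends holomorphically to the complement of the cuts $\{\ii y\,|\,|y|\ge\pi\}$, and it is bounded at a positive distance from them. Hence, $u_r^\alpha$ is holomorphic in $E$ in a strip of half-width larger than $\gamma$. On horizontal lines, it is square integrable against every exponential weight, locally uniformly for complex $(Y,\alpha)$ near the real values. The Paley--Wiener theorem and Cauchy's estimates give the claims.

(b) Since $(u_r^{-\alpha},u_r^\alpha)=\|u_r\|^2$ and $\|u_r\|^2+\|u_{\bar r}\|^2=1$, the $\pi_\alpha(\psi_r)$ satisfy the same anticommutation relations as the $\psi_r$. The two sides of \eqref{com1}, and those of \eqref{com2}, are odd derivations in $X$ which agree on the generators.

(c) The operator $V_\alpha$ extends to an entire function of $\alpha$. For imaginary $\alpha$, the unitary $\e^{-\alpha\cdot K/2}$ fixes $\Psi$, commutes with $L_0$, and conjugates $V$ into $V_\alpha$. Therefore,
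\[
\e^{-\alpha\cdot K/2}\e^{-\ii tL}\Psi=\e^{-\ii t(L_0+V_\alpha)}\Psi .
\]
The right hand side is entire in $\alpha$ by the Dyson series. By the spectral theorem, the identity extends to all $\alpha$.
\end{proof}

\section{Transfer semigroup}
\label{sec:tr}

The norm in Lemma \ref{lem:tilt} (c) involves all the movers emitted up to time $t$. In this section, we pass to a space in which those that have left the sample are gradually forgotten. The parameters $Y$ and $\alpha$ are real and fixed.

Normal ordering, with the creation operators on the left and the annihilation operators on the right, identifies the vector space $\fP$ with $\bigwedge\fk_\gamma\otimes\fS\otimes\bigwedge\bar\fk_\gamma$. We equip the exterior algebras with the Fock norms built on the 1-particle norm $\|\e^{\gamma x}f\|$. On $\fS$, we use the Hilbert--Schmidt norm of the regular representation, which is invariant under the grading and the adjoint. This turns $\fP$ into a pre-Hilbert space.

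\begin{definition}[Moment space]\hfill
\begin{enumerate}
\item $\X$ is the Hilbert space of the continuous linear functionals on $\fP$. The functionals which vanish on the odd elements of $\fP$ are called even and form the subspace $\X^+$. Odd functionals are defined analogously.
\item For $X\in\fP$ and $\nu\in\X$, we set $(X\nu)(A):=\nu(AX)$, $(\nu X)(A):=\nu(XA)$, and $\nu^*(A):=\overline{\nu(A^*)}$.
\item $\mC$ is the closed cone of all $\nu\in\X$ such that $\nu(A^*A)\ge0$ for all $A\in\fP$.
\end{enumerate}
\end{definition}

Fix an orthonormal basis $(\phi_n)$ of $\fk$ consisting of functions with compact support in $x$, and set $g_n:=\e^{-\gamma x}\phi_n$. Then, $\|\nu\|^2$ is the sum of the squared moduli of the moments
\begin{equation}\label{mom}
\nu\big(b^*(g_{n_1})\cdots b^*(g_{n_p})\,S\,b(g_{l_1})\cdots b(g_{l_q})\big).
\end{equation}
Here, both sets of indices are increasing and $S$ runs through an orthonormal basis of $\fS$. We call $p+q$ the degree of the moment and denote the corresponding number operator on $\X$ by $N$. The functionals of degree zero are the products of a functional on $\fS$ with the vacuum state.

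\begin{lemma}[Multiplication]\label{lem:mult}
Let $f\in\fk_\gamma$ and $\nu\in\X$.
\begin{enumerate}
\item The norms of $b(f)\nu$ and $\nu b^*(f)$ are at most $\|\e^{\gamma x}f\|\,\|\nu\|$, and
\[
\sum_n\big(\|b(g_n)\nu\|^2+\|\nu b^*(g_n)\|^2\big)=\|N^{1/2}\nu\|^2 .
\]
\item If $\nu$ has parity $p\in\{0,1\}$, then $\|b^\#(f)\nu+(-1)^p\nu b^\#(f)\|\le\|\e^{-\gamma x}f\|\,\|\nu\|$.
\item Every $X\in\fP$ acts boundedly on $\X$ from both sides, and $X\mC X^*\subseteq\mC$.
\item The functionals $X\rho X'$ with $X,X'\in\fP$ and $\rho$ of degree zero span a dense subspace of $\X$. In particular, the span of $\mC$ is dense in $\X$, and that of $\mC\cap\X^+$ is dense in $\X^+$.
\item If $\nu\in\mC$ and $\nu\neq0$, then $\nu(1)>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) On $\fP$, right multiplication by $b(f)$ and left multiplication by $b^*(f)$ are exterior multiplications by a vector of norm $\|\e^{\gamma x}f\|$. The identity is read off from \eqref{mom}.

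(b) The functional in question vanishes on the elements $A$ of parity $p$. On those of parity $p+1$, its value is $\nu([A,b^\#(f)]_\gr)$. Up to signs which act unitarily, the graded commutator is the interior product with $(f,\cdot\,)$ or its conjugate. For our 1-particle norm, this functional has the norm $\|\e^{-\gamma x}f\|$.

(c) For the fields, boundedness follows from (a) and (b). For $\fS$, it is clear. The last claim follows from $(X\nu X^*)(A)=\nu(X^*AX)$.

(d) Consider $b^*(f_1)\cdots b^*(f_p)\,\rho\,b(f'_1)\cdots b(f'_q)$ with arbitrary $f_i,f'_i\in\fk_\gamma$. This functional has no component of degree larger than $p+q$. Up to signs, its component of degree $p+q$ is the product of $\rho$ with the exterior products of the vectors $\e^{-\gamma x}f_i$ and $\e^{-\gamma x}f'_i$. Such vectors are dense in $\fk$, and induction on the degree proves the first claim. The others follow by polarization and by taking even parts.

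(e) We have $|\nu(A)|^2\le\nu(1)\,\nu(A^*A)$.
\end{proof}

Let $\fB$ be the Banach $*$-algebra obtained by completing $\fP$ with respect to the sum of the norms of left and right multiplication on $\X$. Lemma \ref{lem:mult} (c) extends to $\fB$. Let $\sigma_t$ be the automorphism of $\fP$ which fixes $\fS$ and maps $b^\#(f)$ to $b^\#(f_t)$. For $X\in\fP$, the map $t\mapsto\sigma_t(X)$ is continuous in $\fB$.

\begin{definition}[Transfer semigroup]
For $t\ge0$, we set $T_t^0\nu:=\nu\circ\sigma_{-t}$. The transfer semigroup $T_t$ is obtained by adding to the generator of $T^0_t$ the bounded operator
\[
\nu\mapsto-\ii\,(V_\alpha\nu-\nu V_\alpha^*).
\]
\end{definition}

Since $\|\e^{\gamma x}f_{-t}\|=\e^{-\gamma t}\|\e^{\gamma x}f\|$, the semigroup $T^0_t$ is the product of $\e^{-\gamma tN}$ and a strongly continuous unitary group commuting with $N$. In the interaction picture, we have
\begin{equation}\label{ip}
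T_t\nu=G_t\,(T^0_t\nu)\,G_t^*,\qquad G_t:={\rm Texp}\Big(-\ii\int_0^t\rd s\;\sigma_{t-s}(V_\alpha)\Big)\in\fB ,
\end{equation}
where larger values of $s$ stand to the left. Hence, $T_t$ preserves $\mC$ and commutes with the parity and with $\nu\mapsto\nu^*$. Let $\nu^\omega\in\mC\cap\X^+$ be the product of $\omega_S$ and the vacuum state. Comparing Dyson series, we get from Lemma \ref{lem:tilt} (c) that
\begin{equation}\label{chiT}
\chi_t(\alpha)=(T_t\nu^\omega)(1).
\end{equation}
Moreover, commuting a field through $G_t$ yields the pull-through formula
\begin{equation}\label{pull}
b^\#(f_t)\,T_t\nu=T_t(b^\#(f)\nu)-\ii\int_0^t\rd s\;T_{t-s}\big([b^\#(f_s),V_\alpha]\,T_s\nu\big).
\end{equation}
Taking adjoints gives the corresponding formula for multiplication from the right.

\begin{proposition}[Quasi-compactness]\label{prop:qc}
The spectral radius $r(T_1)$ is strictly positive, and the essential spectral radius satisfies
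\[
r_{\rm ess}(T_1)\le\e^{-\gamma}\,r(T_1).
\]
\end{proposition}

\begin{proof}
Lemma \ref{lem:tilt} (c) implies $\chi_t(\alpha)\ge\e^{-2t\|V_\alpha\|}$. Hence, $r(T_1)>0$ by \eqref{chiT}.

Next, we have $\|N^{1/2}T_s^0\|\le(2\gamma s)^{-1/2}$. This bound is integrable at $s=0$, and Duhamel's formula shows that $C_1:=\|N^{1/2}T_1\|$ is finite.

Fix $t>0$. Let $\Pi_l$ be the orthogonal projection which keeps those moments \eqref{mom} all of whose indices are at most $l$. It has finite rank, and every $\nu\in\X$ satisfies
\begin{equation}\label{tail}
\|(1-\Pi_l)\nu\|^2\le\sum_{n>l}\big(\|b(g_n)\nu\|^2+\|\nu b^*(g_n)\|^2\big).
\end{equation}
We apply \eqref{pull} with $f=(g_n)_{-t}$. By \eqref{com1},
\[
\big\|b(g_n)T_t\nu-T_t\big(b((g_n)_{-t})\nu\big)\big\|\le C_t\,\|\nu\|\sum_r\int_0^t\rd s\;\big|(\phi_n,\e^{-\gamma x}(u_r^\alpha)_s)\big| ,
\]
where $C_t$ does not depend on $n$. The right hand side is square summable in $n$ by the Cauchy--Schwarz inequality and Parseval's identity. The same estimate holds for multiplication from the right by $b^*(g_n)$.

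Furthermore, $(g_n)_{-t}=\e^{-\gamma t}\e^{-\gamma x}(\phi_n)_{-t}$, and the $(\phi_n)_{-t}$ again form an orthonormal basis. Therefore, \eqref{tail} and Lemma \ref{lem:mult} (a) give
\[
\|(1-\Pi_l)T_t\nu\|\le\e^{-\gamma t}\,\|T_t\|\,\|N^{1/2}\nu\|+\varepsilon_l\|\nu\| ,
\]
where $\varepsilon_l\to0$ for $l\to\infty$ at fixed $t$. Replacing $\nu$ by $T_1\nu$, we see that the distance of $T_{t+1}$ from the compact operators is at most $C_1\e^{-\gamma t}\|T_t\|$. We take the $t$-th root, let $t\to\infty$ through the integers, and apply the spectral radius formula in the Calkin algebra.
\end{proof}

We set $\Lambda:=\log r(T_1)$ and $\hT_t:=\e^{-t\Lambda}T_t$. By Proposition \ref{prop:qc} and Lemma \ref{lem:per}, the norm $\|\hT_t\|$ grows at most polynomially in $t$.

\section{Irreducibility}
\label{sec:irr}

Our next aim is to show that the dominant eigenvalue on $\X^+$ is simple. The whole of Assumption \ref{ass} is in force in this section. A functional $h\in\X^*$ is called even if it vanishes on the odd elements of $\X$, and positive if $h(\mC)\subseteq[0,\infty)$.

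\begin{proposition}[Strict positivity]\label{prop:pos}
Let $\mathbb I$ be $\R$ or $[0,\infty)$. For $t\in\mathbb I$, let $\nu_t\in\mC\cap\X^+$, and let $h_t\in\X^*$ be even and positive. Suppose that $h_0\neq0$, that $\sup_t\|h_t\|<\infty$, and that
\[
\nu_{t+s}=\hT_s\nu_t,\qquad h_t=h_{t+s}\circ\hT_s\qquad(s\ge0).
\]
Suppose also that one of the following conditions holds.
\begin{enumerate}[label=(\roman*)]
\item $\mathbb I=\R$, and $\nu_t$ is bounded and has a nonzero limit point for $t\to-\infty$.
\item $\mathbb I=[0,\infty)$, and $\nu_0$ is nonzero and of degree zero.
\end{enumerate}
Then, $h_0(\nu_0)>0$.
\end{proposition}

\begin{proof}
We assume that $h_0(\nu_0)=0$ and show that $h_1=0$, which contradicts $h_0\ne0$.

\smallskip
{\it Step 1 (Words)}\quad
A word is a finite sequence $W=((X_1,t_1),\dots,(X_n,t_n))$ of homogeneous letters $X_i\in\fP$ placed at times $t_1\le\dots\le t_n$ in $\mathbb I$. Let $[t_-,t_+]\subseteq\mathbb I$ contain these times. We denote by $G(W)\in\fB$ the time-ordered exponential of $-\ii\sigma_{t_+-s}(V_\alpha)$ over $s\in[t_-,t_+]$ with the factors $\sigma_{t_+-t_i}(X_i)$ inserted at their places. For two words, we set
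\[
\nu^{W,W'}_{t_+}:=\e^{-(t_+-t_-)\Lambda}\,G(W)\,(T^0_{t_+-t_-}\nu_{t_-})\,G(W')^*,\qquad
\langle W',W\rangle:=h_{t_+}(\nu^{W,W'}_{t_+}).
\]
By \eqref{ip}, the functional $\nu^{W,W'}_{t_+}$ can also be described as follows. We evolve $\nu_{t_-}$ with $\hT$, and along the way we multiply from the left by the letters of $W$ and from the right by the adjoints of the letters of $W'$, each at its time.

This description shows that $\langle W',W\rangle$ does not depend on $t_\pm$. It is continuous in the times of the letters as long as their order within each word is kept. For a fixed number of letters, it is bounded by the product of their $\fB$-norms times a polynomial in the largest $|t_i|$. Likewise, $\|\nu^{W,W}_t\|$ grows at most polynomially in $t$.

Since $h_{t_+}$ is positive, the form $\langle\cdot,\cdot\rangle$ is positive semidefinite on the linear combinations of words. Let $\mW$ be the associated Hilbert space. For fixed $t_\pm$, the vector in $\mW$ defined by $W$ depends linearly and boundedly on $G(W)\in\fB$. Hence, linear identities between the $G(W)$ carry over to $\mW$. We call a word null if it defines the zero vector. By our assumption, the empty word is null.

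\smallskip
{\it Step 2 (Fields in the far past and the far future)}\quad
Let $W$ be a word and $f\in\fk_\gamma$. Let $W^-(t)$ be $W$ preceded by the letter $(b(f_t),t)$. In case (i), Lemma \ref{lem:mult} (a) gives $\|b(f_t)\nu_t\|\le C\e^{\gamma t}$, and this decay dominates the polynomial growth. Thus, $W^-(t)\to0$ in $\mW$ for $t\to-\infty$. In case (ii), we have $b(f)\nu_0=0$, and $W^-(0)$ is null.

Now, let $W^+(t)$ be $W$ followed by $(b^\#(f_t),t)$. We claim that
\begin{equation}\label{out}
W^+(t)\to0\quad\mbox{for }t\to\infty,\quad\mbox{if $W$ is null.}
\end{equation}
For $t$ later than all letters of $W$, the functional $\eta_t:=\nu_t^{W,W}$ is even and evolves with $\hT$. By \eqref{com1} and \eqref{com2}, the commutator in \eqref{pull} is bounded in $\fB$ uniformly in $s$. Hence, the adjoint of \eqref{pull} shows that $\|\eta_t\,b^\#(f_t)\|$ grows at most polynomially. On the other hand, $\|\e^{-\gamma x}f_t\|=O(\e^{-\gamma t})$. Applying Lemma \ref{lem:mult} (b) to the odd functionals $\eta_tb^\#(f_t)$, we get
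\[
b(f_t)\,\eta_t\,b^*(f_t)+b^*(f_t)\,\eta_t\,b(f_t)=\eta_t\,\{b^*(f_t),b(f_t)\}+o(1)=\|f\|^2\eta_t+o(1).
\]
We apply $h_t$ to this equation. The left hand side becomes the sum of the squared norms of the two words $W^+(t)$, and $h_t(\eta_t)=\langle W,W\rangle=0$. This proves \eqref{out}.

\smallskip
{\it Step 3 (Derivatives of the interaction)}\quad
We show that every word whose letters are of the form $\pi_\alpha(Z_i)$, with derivatives $Z_i$ of $V$, is null. We use induction on the total number of operations $\partial_r$ occurring in the word. By continuity, it is enough to consider distinct times in the interior of $\mathbb I$.

Let $W$ be such a word, with letters at the times $t_i$, and suppose that it is null. Fix $r$, and let $f$ be a smooth function of $x$ with compact support, lying in channel $r$. We commute $b(f_{t_+})$ through $G(W)$ by means of \eqref{com1}. In $\mW$, the result is
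\begin{equation}\label{meas}
W^+(t_+)\pm W^-(t_-)=\int_{[t_-,t_+]}\rd\kappa(s)\;(f_s,u_r^\alpha),
\end{equation}
where $W^+$ is formed with $b$. The $\mW$-valued measure $\kappa$ does not depend on $f$ and consists of two parts. Its absolutely continuous part has as density at $s$ the word $W$ with the additional letter $(\pi_\alpha(\partial_rV),s)$, multiplied by $\pm\ii$. The sign is constant between consecutive $t_i$. Its atom at $t_i$ is, up to a sign, the word $W$ with $Z_i$ replaced by $\partial_rZ_i$.

The density grows at most polynomially. We let $t_+\to\infty$, and we let $t_-\to-\infty$ in case (i) and take $t_-=0$ in case (ii). Step 2 yields
\[
\int_{\mathbb I}\rd\kappa(s)\;(f_s,u_r^\alpha)=0 .
\]
By Lemma \ref{lem:tilt} (a), the map sending $f$ to the function
\[
s\mapsto(f_s,u_r^\alpha)=\int\rd E\;\e^{\ii sE}\,\overline{f(E)}\,u_r^\alpha(E)
\]
is continuous on Schwartz space. Hence, the integral vanishes for all Schwartz functions $f$. Since $u_r^\alpha(E)$ is smooth and has no zeros, the range of this map contains all functions whose Fourier transform is smooth and compactly supported. These are dense in Schwartz space. It follows that $\kappa=0$.

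Thus, the atoms of $\kappa$ vanish, and so does its piecewise continuous density. Every word with one more operation $\partial_r$ arises in one of these two ways, and the induction is complete.

\smallskip
{\it Step 4 (Fields)}\quad
We now admit in addition the letters $b^\#(f)$ with $f\in\fk_\gamma$, and we show by induction on their number that all words are still null. Pick one field letter of a given word. If it is an annihilation operator, we commute it to the time $t_-$. If it is a creation operator, we commute it to the time $t_+$.

By \eqref{com1}, \eqref{com2}, and the anticommutation relations, all terms produced on the way are words, or integrals of words, with fewer field letters. They are null. The remaining boundary term is of the form $W^-(t_-)$ or $W^+(t_+)$, where $W$ is null by the induction hypothesis. It is disposed of by Step 2.

Letters placed at equal times multiply. Hence, Lemma \ref{lem:gen} (a) shows that every word is null whose letters are fields, coefficients $V_I$ with $I\ne\emptyset$, or the operator $V_\alpha-H_S$.

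\smallskip
{\it Step 5 (Removal of the coupling)}\quad
Take $t_+=1$ and $t_-\le0$, and let $W$ be a word as at the end of Step 4. We insert $n$ further letters $\ii(V_\alpha-H_S)$, integrate over their ordered times in $[t_-,1]$, and sum over $n\geq 0$. This Dyson series of null words converges in $\fB$. Its sum is $G(W)$ with $V_\alpha$ replaced by $H_S$ in the time-ordered exponential.

Let us choose for $W$ a sequence of letters $(V_{I_i},t_i)$ followed by fields at time $1$. By the Cauchy--Schwarz inequality for the positive functional $h_1$, we obtain
\begin{equation}\label{kill}
h_1\big(X\,(T^0_{1-t_-}\nu_{t_-})\,X'\big)=0
\end{equation}
for all $X'\in\fP$ and for all $X$ of the form
\[
b^\#(f_1)\cdots b^\#(f_l)\,Z_n\cdots Z_1\,\e^{-\ii(1-t_-)H_S},\qquad Z_i:=\e^{-\ii(1-t_i)H_S}V_{I_i}\e^{\ii(1-t_i)H_S},
\]
where $I_i\neq\emptyset$ and $t_-<t_1<\dots<t_n<1$. Equation \eqref{kill} is analytic in the $t_i$ and therefore holds for all real $t_i$. By Lemma \ref{lem:gen} (b), it holds for all $X\in\fP$.

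In case (ii), we take $t_-=0$ and set $\rho:=T_1^0\nu_0=\nu_0$. In case (i), we let $t_-\to-\infty$ along a sequence for which $\nu_{t_-}\to\nu'\neq0$. Then, $T^0_{1-t_-}\nu_{t_-}$ converges to the component $\rho$ of degree zero of $\nu'$, and $\rho(1)=\nu'(1)>0$ by Lemma \ref{lem:mult} (e). In both cases, $h_1$ vanishes on $\fP\rho\fP$ for a nonzero even functional $\rho$ of degree zero.

The annihilator in $\fS$ of $\fS\rho\fS$ is a proper graded ideal. Its unit is an even central projection, so the ideal is zero by Assumption \ref{ass} (c). Thus, $\fS\rho\fS$ spans all functionals of degree zero. Lemma \ref{lem:mult} (d) now implies $h_1=0$.
\end{proof}

\begin{thm}[Spectral gap]\label{thm:gap}
For all $Y\in\mY$ and $\alpha\in\R^{2M}$, there exist $\nu_\alpha\in\mC\cap\X^+$ with $\nu_\alpha(1)=1$, an even positive $h_\alpha\in\X^*$, and constants $C,g>0$ such that, for all $\nu\in\X^+$ and $t\geq0$,
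\begin{equation}\label{gap}
\|\hT_t\nu-h_\alpha(\nu)\,\nu_\alpha\|\le C\e^{-gt}\|\nu\| .
\end{equation}
Moreover, $h_\alpha(\nu^\omega)>0$ for every even state $\omega_S$.
\end{thm}

\begin{proof}
We first apply Lemma \ref{lem:per} to $\hT_t$ on $\X$. There is $\nu\in\mC$ with $Q(0)\nu\neq0$. Since this functional is positive, it does not vanish at $1$. Hence, $(\hT_t\nu)(1)$ does not tend to zero. This quantity depends only on the even part of $\nu$, so the restriction of $\hT_1$ to $\X^+$ has spectral radius $1$. From now on, $n$ and $Q(t)$ denote the objects given by Lemma \ref{lem:per} on $\X^+$. Functionals on $\X^+$ are extended by zero to the odd subspace.

Let $\nu\in\mC\cap\X^+$, and let $y$ be a bounded linear functional which is nonnegative on $Q(0)(\mC\cap\X^+)$. If $Q(0)\nu\neq0$ and $y\circ Q(0)\neq0$, then $\nu_t:=Q(t)\nu$ and $h_t:=y\circ Q(-t)$ are candidates for case (i) of Proposition \ref{prop:pos}. Indeed, they are bounded, and $\nu_0$ is a limit point of $\nu_t$ for $t\to-\infty$ by almost periodicity. The $h_t$ are positive for the two choices of $y$ made below, and we then obtain
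\begin{equation}\label{strict}
y\big(Q(0)^2\nu\big)>0 .
\end{equation}

We first take for $y$ the evaluation at $1$, which is nonnegative on all of $\mC$. Then, \eqref{strict} shows that $Q(0)^2\neq0$. Hence, $n=0$, and $Q(0)$ is a projection onto a finite-dimensional space $\mathbb E$ which contains the range of every $Q(t)$.

The cone $\mC\cap\mathbb E$ is closed, is pointed by Lemma \ref{lem:mult} (e), and spans $\mathbb E$. Suppose that $\dim\mathbb E\ge2$. In the real space of the Hermitian elements of $\mathbb E$, this cone then has a boundary point $\nu\neq0$. There is a supporting functional $y\ne0$ which is nonnegative on $\mC\cap\mathbb E$ and satisfies $y(\nu)=0$. This contradicts \eqref{strict}.

Thus, $\mathbb E$ is spanned by a single positive functional $\nu_\alpha$. On $\mathbb E$, the semigroup $\hT_t$ acts by a phase, which equals $1$ by positivity. We define $h_\alpha$ by $Q(0)=h_\alpha(\cdot)\,\nu_\alpha$, and Lemma \ref{lem:per} gives \eqref{gap}. The last claim is case (ii) of Proposition \ref{prop:pos} with $\nu_t:=\hT_t\nu^\omega$ and $h_t:=h_\alpha$.
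\end{proof}

\section{Heat flux fluctuations}
\label{sec:hf}

We are ready to state the main result. Recall that the laws of $z/t$ under $\mathbb P_t$ satisfy the large deviation principle with rate function $I$ if, for all Borel sets $B\subseteq\R^{2M}$,
\[
-\inf_{\mathring B}I\le\liminf_{t\to\infty}\frac1t\log\mathbb P_t(tB)\le\limsup_{t\to\infty}\frac1t\log\mathbb P_t(tB)\le-\inf_{\bar B}I .
\]
For fixed $\fS$, the interactions which satisfy Assumption \ref{ass} (c) form an open subset of the real vector space of all interactions. Analyticity in $V$ refers to this set.

\begin{thm}[Fluctuations at arbitrary coupling]\label{thm:main}
Let the contact functions satisfy Assumption \ref{ass} (a) and (b). Let $V$ be any interaction, let $Y\in\mY$, and let $\omega_S$ be any even state. Then:
\begin{enumerate}
\item The laws of $z/t$ under $\mathbb P_t$ satisfy the large deviation principle on $\R^{2M}$ with a rate function $I$ which has compact level sets.
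\end{enumerate}
If, in addition, the sample is irreducible, we have:
\begin{enumerate}[resume]
\item For all $\alpha\in\R^{2M}$, the limit
\[
\Lambda(Y,\alpha)=\lim_{t\to\infty}\frac1t\log\chi_t(\alpha)
\]
exists, is independent of $\omega_S$, and is jointly real analytic in $(Y,\alpha,V)$. The rate function is $I(z)=\sup_\alpha(-\alpha\cdot z-\Lambda(Y,\alpha))$.
\item For $t\to\infty$, the states $\omega\circ\tau^t$ converge to a NESS $\omega_+$ which is independent of $\omega_S$. The steady fluxes
\[
J_p(Y):=\omega_+(\Phi_p)=-\partial_{\alpha_p}\Lambda(Y,0)
\]
are real analytic in $(Y,V)$.
\item Under $\mathbb P_t$, the vector $(z-tJ)/\sqrt t$ converges in law to a centered Gaussian with covariance
\begin{equation}\label{cov}
\Sigma_{pq}(Y):=\partial_{\alpha_p}\partial_{\alpha_q}\Lambda(Y,0)=\int_{-\infty}^\infty\rd t\;{\rm Re}\,\big(\omega_+(\tau^t(\Phi_p)\Phi_q)-J_pJ_q\big).
\end{equation}
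The integrand decays exponentially.
\end{enumerate}
\end{thm}

\begin{proof}
(b) Fix a real point $(Y,\alpha,V)$. By Lemma \ref{lem:tilt} (a), the bounded perturbation defining $T_t$ extends holomorphically to a complex neighborhood of this point, and so does the semigroup on $\X^+$. By Theorem \ref{thm:gap}, the operator $T_1$ on $\X^+$ has a simple eigenvalue, and the rest of its spectrum lies in a strictly smaller disc. By analytic perturbation theory \cite[Ch.~VII]{K}, this persists in a smaller neighborhood, with a holomorphic eigenprojection which commutes with all $T_t$. On the range of this projection, $T_t=\e^{t\Lambda}$ with a holomorphic function $\Lambda$. Hence, \eqref{chiT} gives
\begin{equation}\label{asy}
\chi_t=\e^{t\Lambda}\big(c+O(\e^{-gt})\big)
\end{equation}
uniformly in that neighborhood, with some $g>0$ and a holomorphic function $c$. At the real points, $c=h_\alpha(\nu^\omega)>0$. This proves the existence and the analyticity of the limit. Since $\Lambda(Y,\cdot\,)$ is finite and differentiable on all of $\R^{2M}$, the G\"artner--Ellis theorem \cite[Thm.~2.3.6]{DZ} yields the large deviation principle with the stated rate function.

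(a) By Remark \ref{rem:red}, the measure $\mathbb P_t$ is a finite convex combination of counting statistics of irreducible systems, with the time-independent weights $\omega_S(P)$. Hence, the principle holds with the minimum of the rate functions of those components whose weight is positive.

(c) For $\alpha=0$, we have $(T_t\nu)(1)=\nu(1)$. Thus, $\Lambda=0$, and \eqref{gap} shows that $T_t\nu\to\nu(1)\,\nu_+$ exponentially fast for all $\nu\in\X^+$, where $\nu_+$ is the eigenvector for $\alpha=0$. The fields $a^\#(f)$ with $f$ as in Assumption \ref{ass} (a) are represented in $\fP$, and together with $\fS$ they generate a dense subalgebra of $\fA$. For $A$ in this subalgebra, $\omega(\tau^t(A))=(T_t\nu^\omega)(A)$. This proves the convergence to a state $\omega_+$.

The observables $\Phi_p$ belong to this subalgebra. Since $K_p\Psi=0$, we have
\begin{equation}\label{flux}
\e^{\ii tL}K_p\,\e^{-\ii tL}\Psi=\int_0^t\rd s\;\tau^s(\Phi_p)\Psi .
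\end{equation}
Hence, the mean of $z_p/t$ converges to $\omega_+(\Phi_p)$. By \eqref{asy} and Cauchy's estimates, it also converges to $-\partial_{\alpha_p}\Lambda(Y,0)$.

(d) We insert $\alpha=-\ii\xi/\sqrt t$ into \eqref{asy}, expand $\Lambda$ to second order, and use $c=1$ at $\alpha=0$. This shows that the characteristic function of $(z-tJ)/\sqrt t$ converges to $\e^{-\xi\cdot\Sigma\xi/2}$. By Cauchy's estimates, $\Sigma_{pq}$ is also the limit of the covariance of $z_p$ and $z_q$ divided by $t$.

By \eqref{flux}, this covariance is the real part of the integral over $(s,s')\in[0,t]^2$ of the truncated correlation of $\tau^s(\Phi_p)$ and $\tau^{s'}(\Phi_q)$ in the state $\omega$. For $s\ge s'$, the latter equals
\[
\big(T_{s-s'}(\Phi_q\nu-\nu(\Phi_q)\nu)\big)(\Phi_p),\qquad\nu:=T_{s'}\nu^\omega .
\]
The functional $\Phi_q\nu-\nu(\Phi_q)\nu$ is even, vanishes at $1$, and is bounded uniformly in $s'$. Hence, the correlation is $O(\e^{-g(s-s')})$. For $s'\to\infty$ at fixed $s-s'$, it converges to the truncated correlation in $\omega_+$. The case $s\le s'$ follows by complex conjugation, and dominated convergence gives \eqref{cov}.
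\end{proof}

For the last two laws, we need the usual symmetries.

\begin{definition}[Symmetries and equilibrium]\hfill
\begin{enumerate}
\item The system is time reversal invariant if there is an antilinear $*$-automorphism $\Theta$ of $\fA$ which preserves the grading and $\fS$, maps $a(f)$ to $a(\bar f)$, and fixes $V$.
\item It is gauge-invariant if there is an even selfadjoint $N_S\in\fS$ such that $V$ commutes with $N_S+K_2+K_4+\dots+K_{2M}$.
\item An equilibrium point is a vector $Y_0=(\beta,-\beta\mu,\dots,\beta,-\beta\mu)\in\mY$, where $\mu=0$ unless the system is gauge-invariant.
\end{enumerate}
\end{definition}

\begin{thm}[Fluctuation symmetry and linear response]\label{thm:sym}
Let Assumption \ref{ass} hold, and let the system be time reversal invariant. Then:
\begin{enumerate}
\item For all $Y\in\mY$ and all $\alpha,z\in\R^{2M}$,
\[
\Lambda(Y,\alpha)=\Lambda(Y,Y-\alpha),\qquad I(-z)=I(z)+Y\cdot z .
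\]
In particular, the entropy production rate $Y\cdot z/t$ satisfies a large deviation principle whose rate function obeys $I_{\rm ep}(-s)=I_{\rm ep}(s)+s$ for all $s\in\R$.
\item At an equilibrium point $Y_0$, the NESS is the thermal equilibrium state $\omega_{\rm eq}$ of the coupled system, $J(Y_0)=0$, and
\begin{equation}\label{gk}
\frac{\partial J_p}{\partial Y_q}(Y_0)=\frac12\int_{-\infty}^\infty\rd t\;{\rm Re}\;\omega_{\rm eq}\big(\tau^t(\Phi_p)\Phi_q\big)=\frac{\partial J_q}{\partial Y_p}(Y_0).
\end{equation}
\end{enumerate}
\end{thm}

\begin{proof}
By Theorem \ref{thm:main}, we may take for $\omega_S$ the normalized trace of the regular representation of $\fS$. Then, $\omega$ is a KMS state for the group implemented by $Y\cdot K$.

(a) The unitary $U_t:=\e^{\ii tL_0}\e^{-\ii tL}\in\fA$ is entire for the action of $K$. Writing $A_{[\alpha]}:=\e^{-\alpha\cdot K/2}A\,\e^{\alpha\cdot K/2}$, we have $\chi_t(\alpha)=\omega(A^*A)$ with $A:=(U_t)_{[\alpha]}$. The KMS condition gives
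\[
\omega(A^*A)=\omega(B^*B),\qquad B:=(A_{[-Y]})^*=(U_t^*)_{[Y-\alpha]} .
\]
Since $U_t^*=\tau_0^t(U_{-t})$ and $\omega$ is invariant under $\tau_0$, this reads $\chi_t(\alpha)=\chi_{-t}(Y-\alpha)$. The map $\Theta$ sends $(U_t)_{[\alpha]}$ to $(U_{-t})_{[\alpha]}$ and satisfies $\omega\circ\Theta=\bar\omega$. Hence, $\chi_{-t}=\chi_t$, which proves the symmetry of $\Lambda$. The symmetry of $I$ follows by Legendre transformation, and the last claim follows from the contraction principle.

(b) We first show that, for all $Y$ and $\alpha$,
\begin{equation}\label{trans}
\Lambda(Y,\alpha+Y_0)=\Lambda(Y,\alpha).
\end{equation}
Let $v:=(1,0,\dots,1,0)$, so that $v\cdot K=L_0$. Since $V$ is entire for $\tau_0$, the operators $\e^{-cL_0/2}\e^{cL/2}$ and $\e^{-cL/2}\e^{cL_0/2}$ are bounded for all $c\in\R$. Therefore,
\[
\chi_t(cv)\le\|\e^{-cL_0/2}\e^{cL/2}\|^2\,\|\e^{-cL/2}\e^{cL_0/2}\|^2
\]
uniformly in $t$, and $\Lambda(Y,cv)\le0$ for all $c$. A finite convex function which is bounded above on a line is constant along all parallel lines. In the gauge-invariant case, the same argument applies to the direction $(0,1,\dots,0,1)$, since the total particle transfer is bounded by $2\|N_S\|$. This proves \eqref{trans}.

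Combining (a) with \eqref{trans}, we get, for all small $X\in\R^{2M}$,
\[
\Lambda(Y_0+X,\alpha)=\Lambda(Y_0+X,X-\alpha).
\]
For $X=0$, this implies $J(Y_0)=0$. By Theorem \ref{thm:main} (b), we may differentiate with respect to $\alpha_p$ and $X_q$ at the origin. This gives $2\,\partial_{Y_q}J_p(Y_0)=\Sigma_{pq}(Y_0)$, and the matrix $\Sigma$ is symmetric.

It remains to identify $\omega_+$ in \eqref{cov}. By the perturbation theory of KMS states \cite[Sec.~5.4]{BR}, the state $\omega_{\rm eq}$ is a multiple of $\omega(B^*\cdot B)$ with
\[
B:=\e^{-(Y_0\cdot K+\beta V-\beta\mu N_S)/2}\,\e^{Y_0\cdot K/2}.
\]
The Dyson series of $B$ involves only $N_S$ and the $V_{sY_0}$ with $s\in[0,1]$, and so it converges in $\fB$. Hence, $\omega_{\rm eq}$ is given by a multiple of $B\nu^\omega B^*\in\X^+$. As in the proof of Theorem \ref{thm:main} (c), it follows that $\omega_{\rm eq}\circ\tau^t\to\omega_+$. Since $\omega_{\rm eq}$ is invariant, $\omega_{\rm eq}=\omega_+$.
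\end{proof}

We close with three standard models. In all of them, the contact functions are real and satisfy Assumption \ref{ass} (a) and (b). The models are then gauge-invariant and time reversal invariant, with $\Theta$ given by complex conjugation in the natural bases.

\begin{example}[Anderson model]
Let $\fS$ be generated by two fermionic modes $d_\uparrow$ and $d_\downarrow$ with occupation numbers $n_\uparrow$ and $n_\downarrow$. Let each reservoir $k\in\{L,R\}$ have two channels $(k,\uparrow)$ and $(k,\downarrow)$, and set
\[
V:=\epsilon\,(n_\uparrow+n_\downarrow)+U\,n_\uparrow n_\downarrow+\sum_{k,\varsigma}\lambda_k\,(\psi_{k\varsigma}\,d_\varsigma+d_\varsigma^*\,\psi_{k\varsigma}^*),
\]
where $\epsilon,U,\lambda_L,\lambda_R\in\R$ and $\lambda_L\neq0$. The $d_\varsigma$ and $d_\varsigma^*$ occur among the coefficients, so the sample is irreducible. Theorems \ref{thm:main} and \ref{thm:sym} hold for all values of the parameters, at all positive temperatures and all voltages. In particular, the generating function of the quasifree model continues analytically from $U=0$ to all real $U$.
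\end{example}

\begin{example}[Kondo model]
Let $\fS=\C^{2\times2}$ carry the trivial grading, and denote its spin operators by $S^1,S^2,S^3$. With the same channels as above and the Pauli matrices $\sigma^i$, set
\[
V:=\sum_{k,k'}\lambda_{kk'}\sum_{i,\varsigma,\varsigma'}S^i\,\sigma^i_{\varsigma\varsigma'}\,\psi_{k\varsigma}\,\psi_{k'\varsigma'}^* ,
\]
where $(\lambda_{kk'})$ is a nonzero real symmetric matrix. The coefficients generate $\C^{2\times2}$, and both theorems apply for exchange couplings of any size and sign.
\end{example}

\begin{example}[Interacting chain]
Consider a finite chain of fermionic modes $d_1,\dots,d_n$ with nonzero real nearest neighbor hopping amplitudes, arbitrary potentials, and arbitrary density--density interactions. Attach a lead to each end by a nonzero real tunneling term. The algebra generated by the $V_I$ contains $d_1$ and $H_S$. If it contains $d_1,\dots,d_l$, then it contains the coefficients of the expansion of $H_S$ in normally ordered monomials in these modes. The coefficient of $d_l^*$ is a nonzero multiple of $d_{l+1}$. Hence, the sample is irreducible, and both theorems apply.
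\end{example}

\begin{remark}
Exponential decay in $x$ enters through the factor $\e^{-\gamma}$ in Proposition \ref{prop:qc}. For a lattice lead, the contact functions have compact support in energy, and no such $\gamma>0$ is available. We leave open whether Theorem \ref{thm:main} extends to that case.
\end{remark}

\appendix
\section{Peripheral spectrum}
\label{app}

The following lemma is standard. We include the proof since our cone is not assumed to have interior points or a lattice structure.

\begin{lemma}[Leading asymptotics]\label{lem:per}
Let $\hT_t$ be a strongly continuous semigroup on a complex Banach space, and let it preserve a closed convex cone with dense span. Suppose that $r_{\rm ess}(\hT_1)<r(\hT_1)=1$. Then, there are an integer $n\ge0$ and a finite sum $Q(t)=\sum_\xi\e^{\ii\xi t}Q_\xi$, with real $\xi$ and operators $Q_\xi$ of finite rank, such that:
\begin{enumerate}
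\item $Q(0)\neq0$, and $\|t^{-n}\hT_t-Q(t)\|\to0$ for $t\to\infty$.
\item For all $t\in\R$ and $s\ge0$, the operator $Q(t)$ preserves the cone, and $\hT_sQ(t)=Q(t)\hT_s=Q(t+s)$.
\item If $n\ge1$, then $Q(0)^2=0$. If $n=0$, then $Q(0)$ is a projection whose range contains that of every $Q(t)$, and the convergence in (a) is exponentially fast.
\end{enumerate}
\end{lemma}

\begin{proof}
The spectrum of $\hT_1$ on the unit circle consists of finitely many isolated eigenvalues of finite algebraic multiplicity, and the rest of the spectrum lies in a smaller disc. The corresponding Riesz projection commutes with all $\hT_t$. On its kernel, $\hT_t$ decays exponentially. On its range, $\hT_t$ is a matrix semigroup whose generator has a Jordan decomposition $\sum_\xi(\ii\xi P_\xi+D_\xi)$, with real $\xi$, projections $P_\xi$, and nilpotent $D_\xi$.

Let $n$ be the largest integer for which some $D_\xi^nP_\xi$ is nonzero, and set $Q_\xi:=D_\xi^nP_\xi/n!$. This gives (a), (c), and the identities in (b). Finally, there is a sequence $t_l\to\infty$ such that $\e^{\ii\xi t_l}\to1$ for all the $\xi$. Then, $Q(t)=\lim_{l\to\infty}(t+t_l)^{-n}\hT_{t+t_l}$, and so $Q(t)$ preserves the cone.
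\end{proof}

\end{document}
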